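\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\eps{\varepsilon}
\def\one{{\mathbf 1}}
\def\bA{{\mathbf A}}
\def\frakG{{\mathfrak G}}
\def\scripte{{\mathcal E}}
\def\scriptf{{\mathcal F}}
\def\scriptt{{\mathcal T}}
\def\ent{{\mathsf h}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\Var{\operatorname{Var}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\Norm}[1]{\Big\|#1\Big\|}

\begin{document}

\title[Dimension-free stability of Young's inequality]{Dimension--Free Stability of Young's Inequality, with Optimal Dependence on the Exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

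\begin{abstract}
For complex-valued functions on $\R^d$, the deficit in Young's inequality with exponents $p_1,p_2,p_3$ is at least $c\min_j(1-p_j^{-1})$ times the squared Hellinger distance to the extremizers, where $c>0$ is an absolute constant. Apart from the value of $c$, this is optimal in every dimension and for all exponents. A dimension-free stability estimate for the entropy power inequality follows.
\end{abstract}
\maketitle

\section{Introduction}

Let $p_1,p_2,p_3\in(1,\infty)$ satisfy $\sum_jp_j^{-1}=2$. For a triple $f=(f_1,f_2,f_3)$ of complex-valued functions on $\R^d$, set
\[
\scriptt(f)=\iint f_1(x)f_2(y)f_3(-x-y)\,dx\,dy.
\]
Call $f$ \emph{normalized} if $\norm{f_j}_{p_j}=1$ for each $j$. The sharp Young inequality of Beckner \cite{beckner} and Brascamp--Lieb \cite{BL} says that every normalized triple has nonnegative deficit
\[
\delta(f)=1-\bA^{-d}|\scriptt(f)|,\qquad
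\bA^2=\prod_{j=1}^3\frac{p_j^{1/p_j}}{(p_j')^{1/p_j'}}.
\]
The deficit vanishes on the set $\frakG$ of normalized triples of the form
\[
G_j(x)=\lambda_j\exp\big(-p_j'Q(x-z_j)+i\xi\cdot x\big),
\]
where $\lambda_j\in\C$, $\xi\in\R^d$, $z_1+z_2+z_3=0$, and $Q$ is a positive definite real quadratic form.

Christ \cite{christ} proved that for fixed dimension and exponents, a triple with small deficit lies near $\frakG$. His argument gives no rate. Here we determine the rate as a function of the deficit, the dimension and the exponents simultaneously.

The function $f_j^\sharp=f_j|f_j|^{p_j/2-1}$ is a unit vector in $L^2$. Define
\[
D(f)^2=\inf_{G\in\frakG}\sum_{j=1}^3\norm{f_j^\sharp-G_j^\sharp}_2^2,
\qquad
\theta=\min_j\frac1{p_j'}.
\]
For nonnegative functions, $\norm{f_j^\sharp-G_j^\sharp}_2$ is the Hellinger distance between the probability densities $f_j^{p_j}$ and $G_j^{p_j}$.

\begin{theorem}\label{thm:main}
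There exist absolute constants $c,C\in(0,\infty)$ such that for every $d\ge1$, all $p_j\in(1,\infty)$ with $\sum_jp_j^{-1}=2$, and every normalized complex-valued triple $f$,
\begin{equation}\label{eq:main}
c\,\theta\,D(f)^2\le\delta(f)\le C\,D(f)^2.
\end{equation}
The factor $\theta$ is optimal: for every $d$ and all such exponents, some normalized triple satisfies $D(f)\ge c$ and $\delta(f)\le\theta$.
\end{theorem}

In the formulation of \cite{christ}, the result reads as follows.

\begin{corollary}\label{cor:pair}
There is an absolute constant $C$ with the following property. Let $p,q,r\in(1,\infty)$ satisfy $r^{-1}=p^{-1}+q^{-1}-1$. Let $\bA$ and $\theta=\min(1/p',1/q',1/r)$ be associated to $(p,q,r')$. If $f\in L^p(\R^d)$ and $g\in L^q(\R^d)$ are nonzero and $\norm{f*g}_r\ge(1-\delta)\bA^d\norm f_p\norm g_q$, then some extremizing pair $(F,G)$ satisfies
\[
\frac{\norm{f-F}_p}{\norm f_p}\le C\Big(\frac\delta\theta\Big)^{1/\max(2,p)},
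\qquad
\frac{\norm{g-G}_q}{\norm g_q}\le C\Big(\frac\delta\theta\Big)^{1/\max(2,q)}.
\]
\end{corollary}

Because the dependence on the exponents is optimal, \eqref{eq:main} survives the limit $p_1,p_2\to1$ by which Lieb \cite{lieb} derived the entropy power inequality. Write $\ent(X)=-\int f\log f$ when $X$ has density $f$, and let $\gamma_{m,\Sigma}$ be the Gaussian density with mean $m$ and covariance $\Sigma$.

\begin{corollary}\label{cor:epi}
There is an absolute constant $c>0$ with the following property. Let $X,Y$ be independent random vectors in $\R^d$ with densities $f,g$ and finite entropies. Then for every $\lambda\in(0,1)$,
\begin{multline*}
\ent\big(\sqrt\lambda X+\sqrt{1-\lambda}\,Y\big)-\lambda\ent(X)-(1-\lambda)\ent(Y)\\
\ge c\lambda(1-\lambda)\inf_{m,m',\Sigma}
\Big(\norm{\sqrt f-\sqrt{\gamma_{m,\Sigma}}}_2^2+\norm{\sqrt g-\sqrt{\gamma_{m',\Sigma}}}_2^2\Big).
\end{multline*}
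\end{corollary}

Several quantitative forms of Christ's theorem are known. Christ obtained one for $p_j\le2$ from his sharpened Hausdorff--Young inequality \cite{christHY}. He later proved a quadratic bound for exponents in compact subsets of $(1,2)^3$, with a constant depending on the subset and on $d$; see \cite[Theorem 1.1]{oneill} for the statement. Bennett and Christ \cite{BC} showed that the powers $\max(2,p_j)$, which appear in Corollary~\ref{cor:pair}, cannot be improved.

The closest earlier result is that of Ammari \cite{ammari}, extended by Ammari and Figalli \cite{AF}. It applies to all extremizable Brascamp--Lieb data. For Young's inequality it gives $\delta(f)\ge c(d,p_1,p_2,p_3)D(f)^2$ for nonnegative functions, with an unspecified constant, along with the corresponding $L^{p_j}$ bounds. Theorem~\ref{thm:main} removes the dependence on $d$, identifies the dependence on the exponents, and treats complex-valued functions in the full range. Our absolute constants are effective, but we have not computed them.

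For the entropy power inequality, El Fartass, Gavalakis and Kontoyiannis \cite{EGK} used Christ's theorem to prove $L^1$ stability without a rate, for fixed $d$ and $\lambda=\frac12$. Corollary~\ref{cor:epi} bounds the $L^1$ distance by an absolute constant times the square root of the deficit in that case. Quantitative bounds under log-concavity hypotheses are in \cite{CFP,EM}. For general densities, stability fails in relative entropy and in the quadratic Wasserstein distance \cite{CFP}.

Our proof combines a local analysis based on a spectral gap, in the manner of Bianchi and Egnell \cite{BE}, with a continuous deformation. Dolbeault, Esteban, Figalli, Frank and Loss \cite{DEFFL} used such a scheme, with truncations, to obtain dimension-free stability for the logarithmic Sobolev inequality, and \cite{AF} uses it with the heat flow. Our deformation is a form of Eldan's stochastic localization \cite{eldan}, stopped at a random time, and it applies directly to complex-valued functions. The basic identity \eqref{eq:ito} is the Brownian form of the heat flow monotonicity of \cite{CLL,BCCT}; compare \cite{lehec}.

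Most of the work lies in making the local analysis uniform as the exponents degenerate. The spectral gap then closes, and a termwise Taylor expansion has errors much larger than its main term. We truncate by stopping three martingales instead. In \S\S\ref{sec:rare}--\ref{sec:stopped} we show that the errors of this truncation shrink together with the gap.

Throughout, constants implicit in $\lesssim$, $\asymp$ and $O(\cdot)$ are absolute. The parameter $\eps>0$ is always smaller than a suitable absolute constant, and $\ell=\log(1/\eps)$. The symbol $o_\eps(1)$ denotes a quantity which is $O(\ell^{-1/4})$. We write $\Var(b)=\E|b-\E b|^2$.

\section{Passage to Gauss space}\label{sec:gauss}

Set $c_j=1/p_j$, $\theta_j=1-c_j$ and $w_j=(c_j\theta_j)^{1/2}$. Then $\sum c_j=2$ and $\sum\theta_j=1$. Since $\scriptt$ is symmetric, we may assume that $\theta=\theta_1\le\theta_2\le\theta_3$. Define
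\[
\kappa=\theta_1/\theta_2\in(0,1].
\]
We have $c_1,c_2\ge\frac12$, $\theta_3\ge\frac13$ and $\theta_2\le c_3\le2\theta_2$. Hence
\[
w_1^2\asymp\theta,\qquad w_2^2\asymp w_3^2\asymp\theta_2.
\]

Identify with $\R^2$ the plane in $\R^3$ orthogonal to $(\sqrt{\theta_j})_j$, and let $\sqrt{c_j}\,u_j$ be the projection of the $j$th coordinate vector onto it. The $u_j$ are unit vectors, and
\begin{equation}\label{eq:frame}
\sum c_ju_j\otimes u_j=I,\quad \sum w_ju_j=0,\quad
\rho_{ij}:=u_i\cdot u_j=-\frac{w_iw_j}{c_ic_j}\ \ (i\ne j).
\end{equation}
Thus $1-\rho_{ij}^2=\theta_k/(c_ic_j)$ when $\{i,j,k\}=\{1,2,3\}$. For $j=2,3$ we have $\theta_j\le c_1$ and $c_j\ge\theta_1+\theta_2$. With $\rho=|\rho_{23}|$, it follows that
\begin{equation}\label{eq:angles}
\rho_{12}^2,\ \rho_{13}^2\le\frac\kappa{1+\kappa}\le\frac12,\qquad
\frac\kappa2\le1-\rho^2\le2\kappa,\qquad \frac{1-\rho}{1+\rho}\ge\frac\kappa8.
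\end{equation}
Moreover $|u_2+u_3|^2=2(1-\rho)\le4\kappa$, and $|w_2-w_3|\le w_1$ by \eqref{eq:frame}.

Let $(B(t))_{0\le t\le1}$ be a standard Brownian motion in $\R^2\otimes\R^d$, with its usual filtration $(\scriptf_t)$. The processes $B_j=u_j\cdot B$ are standard Brownian motions in $\R^d$ with correlations $\rho_{ij}$. Let $\gamma$ denote the standard Gaussian measure on $\R^d$, and also its density. Put
\[
g_j(x)=w_j^{dc_j}f_j(w_jx)\gamma(x)^{-c_j},\qquad
\Lambda(g)=\E\prod_jg_j(B_j(1)).
\]
By \eqref{eq:frame}, $B(1)$ has density $\prod_j\gamma(u_j\cdot z)^{c_j}$. The map $z\mapsto(w_1u_1\cdot z,w_2u_2\cdot z)$ has Jacobian $(\theta_1\theta_2\theta_3)^{d/2}$. Therefore $\Lambda(g)=\bA^{-d}\scriptt(f)$.

The map $f_j\mapsto g_j$ is an isometry onto $L^{p_j}(\gamma)$, and the induced map $f_j^\sharp\mapsto g_j^\sharp$ is unitary onto $L^2(\gamma)$. We transfer the notations $\delta,D,\frakG$ to this setting. Then $\delta(g)=1-|\Lambda(g)|$, and $\frakG$ consists of the triples with
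\begin{equation}\label{eq:extremizers}
G_j^\sharp(x)=e^{i\beta_j+iw_j\xi\cdot x}\big(\gamma_{u_j\cdot m,\Sigma}(x)/\gamma(x)\big)^{1/2},
\end{equation}
where $\beta_j\in\R$, $\xi\in\R^d$, $m\in\R^2\otimes\R^d$ and $\Sigma>0$.

Call $g$ \emph{regular} if each $g_j$ is the exponential of a smooth complex-valued function which is bounded along with each of its derivatives. Regular normalized triples are dense among normalized triples. The Mazur map $g_j\mapsto g_j^\sharp$ is continuous from $L^{p_j}$ to $L^2$, so $D$ is continuous, as is $\delta$.

For a regular normalized triple define
\begin{gather*}
M_j(t)=\E\big[|g_j(B_j(1))|^{p_j}\mid\scriptf_t\big],\qquad L_j=\log M_j,\qquad F=\prod_jM_j^{c_j}.
\end{gather*}
Then $M_j(0)=1$ and $dM_j=M_jv_j\cdot dB_j$, where $v_j$ is bounded and adapted to $B_j$ alone. Thus
\[
dL_j=v_j\cdot dB_j-\tfrac12|v_j|^2dt.
\]
Set $V=\sum_jw_jv_j$. By It\^o's formula and \eqref{eq:frame}, the drift of $F$ is
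\[
\tfrac12F\Big(\sum_{i,j}c_ic_j(u_i\cdot u_j)\,v_i\cdot v_j-\sum_jc_j|v_j|^2\Big)=-\tfrac12F|V|^2.
\]
So $F$ is a supermartingale, and
\begin{equation}\label{eq:ito}
\tfrac12\E\int_0^1F|V|^2\,dt=1-\E F(1)\le\delta(g).
\end{equation}

We will use Nelson's hypercontractive inequality \cite{nelson}, \cite[Chapter 5]{janson}. If $Y,Y'$ are jointly Gaussian Brownian motions with correlation $\varrho$, then
\begin{equation}\label{eq:nelson}
\norm{\E[\Phi(Y)\mid Y']}_q\le\norm{\Phi(Y)}_p
\quad\text{if }1<p\le q\text{ and }\varrho^2(q-1)\le p-1.
\end{equation}
In particular, for nonnegative functionals,
\begin{equation}\label{eq:twofunction}
\E\,\Phi(B_2)\Psi(B_3)\le\norm{\Phi(B_2)}_{1+\rho}\norm{\Psi(B_3)}_{1+\rho}.
\end{equation}
Let $\Phi^{(k)}$ denote the component of $\Phi$ in the $k$th Wiener chaos. For a function of the endpoint of the path, this is its Hermite component of degree $k$. By \eqref{eq:nelson} with $(p,q)=(\frac43,2)$ and H\"older's inequality,
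\begin{equation}\label{eq:lowchaos}
\norm{\Phi^{(1)}}_2+\norm{\Phi^{(2)}}_2\lesssim\norm\Phi_1^{1/2}\norm\Phi_2^{1/2}.
\end{equation}

\section{Reduction to small perturbations}\label{sec:reduction}

Let $\hat w=w/|w|$, where $w=(w_1,w_2,w_3)$. For $h\in L^2(\gamma)^3$ define
\[
\Pi(h)^2=\Norm{\sum_ju_j\otimes\Re h_j^{(1)}}_2^2+\Norm{\sum_j\Re h_j^{(2)}}_2^2+\Norm{\sum_j\hat w_j\Im h_j^{(1)}}_2^2.
\]
The following estimate will be proved in \S\S\ref{sec:rare}--\ref{sec:phases}.

\begin{proposition}\label{prop:local}
Let $g$ be normalized, and write $g_j^\sharp=1+h_j$. If $\sum_j\norm{h_j}_2^2\le\eps^2$, where $\eps$ is smaller than an absolute constant, then
\[
\sum_j\Var(h_j)\lesssim\theta^{-1}\delta(g)+\Pi(h)^2+o_\eps(1)\eps^2.
\]
\end{proposition}

We first deduce the lower bound in \eqref{eq:main} from it.

\begin{lemma}\label{lem:local}
There exist absolute constants $\eps_0,c_0\in(0,1)$ such that $\delta(g)\ge c_0\theta D(g)^2$ whenever $D(g)\le\eps_0$.
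\end{lemma}

\begin{proof}
When $D<1$, the infimum defining $D$ is attained. Indeed, suppose that the parameters $(\Sigma,m,\xi)$ of a minimizing sequence leave every compact set. Then along a subsequence, some $G_j^\sharp$ tends weakly to zero. Either its mass concentrates on thin slabs, or its mass leaves every ball, or the Riemann--Lebesgue lemma applies. This forces $\norm{g_j^\sharp-G_j^\sharp}_2^2\to2$, a contradiction.

In the original variables, consider the transformations
\[
f_j\mapsto e^{i\beta_j+i\xi\cdot x}|\det P|^{c_j}f_j(P(x-z_j)),
\qquad P\in\mathrm{GL}(d),\quad \textstyle\sum z_j=0.
\]
They preserve $\delta$, act unitarily on each $f_j^\sharp$, and act transitively on $\frakG$. So we may assume that the minimizer in Gauss space is $(1,1,1)$. Then $g_j^\sharp=1+h_j$ with $\sum\norm{h_j}_2^2=\eps^2$, where $\eps=D(g)$ may be assumed positive.

Differentiating \eqref{eq:extremizers} at $(1,1,1)$ gives the tangent vectors
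\[
\Big(i\beta_j+iw_j\xi\cdot x+\tfrac12(u_j\cdot m)\cdot x+\tfrac14(x\cdot\Sigma'x-\operatorname{tr}\Sigma')\Big)_j,
\]
with $\Sigma'$ any real symmetric matrix. By minimality, $h$ is orthogonal to all of them in the real inner product. Hence $\Pi(h)=0$ and $\Im\int h_j\,d\gamma=0$. The normalization gives $\Re\int h_j\,d\gamma=-\frac12\norm{h_j}_2^2$. Proposition~\ref{prop:local} now yields
\[
\eps^2-\eps^4\lesssim\theta^{-1}\delta(g)+o_\eps(1)\eps^2,
\]
which proves the lemma for small $\eps_0$.
\end{proof}

\begin{lemma}\label{lem:global}
If $D(g)>\eps_0$, then $\delta(g)\ge c_0\theta\eps_0^2$.
\end{lemma}

\begin{proof}
We may assume that $g$ is regular. Define random normalized triples
\[
g_j^t(x)=M_j(t)^{-c_j}g_j\big(B_j(t)+\sqrt{1-t}\,x\big).
\]
By the Markov property,
\[
F(t)\Lambda(g^t)=\E\Big[\prod_jg_j(B_j(1))\Bigm|\scriptf_t\Big],
\]
which is a bounded continuous martingale. The process $D(g^t)$ is adapted, and is continuous by dominated convergence. It starts above $\eps_0$. It ends at $0$, since $g^1$ is a triple of unimodular constants.

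Let $\sigma$ be the first time at which $D(g^t)=\eps_0$. By optional stopping and Lemma~\ref{lem:local},
\[
|\Lambda(g)|\le\E\,F(\sigma)|\Lambda(g^\sigma)|\le(1-c_0\theta\eps_0^2)\,\E F(\sigma)\le1-c_0\theta\eps_0^2.\qedhere
\]
\end{proof}

Since $D^2\le12$ always, these two lemmas give the lower bound in \eqref{eq:main}.

\section{Rare events are nearly independent}\label{sec:rare}

When $\kappa$ is small, $B_3$ is close to $-B_2$, while $B_1$ is weakly correlated with each of them. This weak correlation supplies the factor $\kappa$ in the next two lemmas.

\begin{lemma}\label{lem:rare}
Let $\{i,j\}$ be $\{1,2\}$ or $\{1,3\}$. Let $s$ be a function of $B_i$ with $0\le s\le1$ and $\E s\lesssim\eps^2$. Let $R\ge0$ be any random variable with $\E R^2\lesssim\eps^2$. Then
\[
\E\big(\E[s\mid B_j]^{1/3}R\big)\le o_\eps(1)\big(\E R+\kappa\eps^2\big).
\]
If $R$ is a function of $B_j$, then $\E(sR)$ obeys the same bound.
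\end{lemma}

\begin{proof}
Let $\bar s=\E[s\mid B_j]$. Choose $\eta\asymp\eps^2$ with $\E s\le\eta\le\frac12$, and let $q=1+7(1+\kappa^{-1})$. By \eqref{eq:angles} and \eqref{eq:nelson}, $\norm{\bar s}_q\le\norm s_8\le\eta^{1/8}$. Hence
\[
\PP(\bar s>\eta^{1/56})\le\eta^{3q/28}\le\eta^{3/2}\,2^{-\frac34(\kappa^{-1}-1)}\lesssim\kappa^2\eps^3.
\]
Applying Cauchy--Schwarz on this event gives
\[
\E(\bar s^{1/3}R)\le\eta^{1/168}\E R+O(\kappa\eps^{5/2}).
\]
The last assertion holds because $\E(sR)=\E(\bar sR)$ in that case, and $\bar s\le\bar s^{1/3}$.
\end{proof}

The pair $(B_2,B_3)$ determines $B_1$, so no such bound for $\E(sR)$ holds for general functions $R$ of that pair. It does hold for squares of sums, and it retains any cancellation between the two summands.

\begin{lemma}\label{lem:robust}
Let $s$ be a function of $B_1$ with $0\le s\le1$ and $\E s\lesssim\eps^2$. Let $W=b_2(B_2)+b_3(B_3)$, where $b_2,b_3$ take values in a Hilbert space and $\E|b_j|^4\lesssim\eps^2$. Then
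\[
\E\,s|W|^2\le o_\eps(1)\big(\E|W|^2+\kappa\eps^2\big).
\]
\end{lemma}

\begin{proof}
Let $B''$ be a Brownian motion independent of $B$, and let $B'=-\rho B_3+\sqrt{1-\rho^2}B''$. Given $B_3$, the processes $B_2$ and $B'$ are independent and have the same law. So $\Delta=b_2(B_2)-b_2(B')$ satisfies
\[
W=\E[W\mid B_3]+\E[\Delta\mid B],\qquad
\E|\Delta|^2=2\E\big|W-\E[W\mid B_3]\big|^2\le2\E|W|^2.
\]
Lemma~\ref{lem:rare} with $R=|\E[W\mid B_3]|^2$ handles the first summand.

For the second, write $-B_3=\rho B_2+\sqrt{1-\rho^2}\,Y$. Then
\[
B'=\rho^2B_2+\sqrt{1-\rho^4}\,Y',\qquad Y'=\frac{\rho Y+B''}{\sqrt{1+\rho^2}}.
\]
The pair of Brownian motions $(Y,Y')$ is independent of $B_2$, and its squared correlation is $\rho^2/(1+\rho^2)\le\frac12$. For fixed $B_2$, the variable $\Delta$ is a function of $Y'$, and conditioning on $B$ amounts to conditioning on $Y$. By H\"older's inequality and \eqref{eq:nelson}, applied to $|\Delta|$ with $(p,q)=(2,3)$,
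\[
\E\big[s\,|\E[\Delta\mid B]|^2\bigm|B_2\big]\le\E[s\mid B_2]^{1/3}\,\E\big[|\Delta|^2\bigm|B_2\big].
\]
Take expectations and apply Lemma~\ref{lem:rare} with $R=|\Delta|^2$.
\end{proof}

\section{Control of the stopped martingales}\label{sec:stopped}

It suffices to prove Proposition~\ref{prop:local} for regular triples, and it is trivial when $\delta(g)>\theta\eps^2$. Until the end of \S\ref{sec:phases}, we therefore assume that $g$ is regular and normalized, and that
\begin{equation}\label{eq:standing}
\norm{h_j}_2\lesssim\eps,\qquad \delta:=\delta(g)\le\theta\eps^2.
\end{equation}
Write $1+h_j=\sqrt{\varphi_j}\,\omega_j$, where $\varphi_j=|g_j|^{p_j}$ and $|\omega_j|=1$. We regard these functions as random variables by evaluating them at $B_j(1)$. Pointwise,
\begin{equation}\label{eq:polar}
|\sqrt{\varphi_j}-1|\le|h_j|,\quad|\omega_j-1|\le2|h_j|,\quad|\omega_j-1-i\Im h_j|\lesssim|h_j|^2.
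\end{equation}

Let $L_j^*(t)=\max_{t'\le t}|L_j(t')|$. Let $\tau_j$ be the first time at which $|L_j|=3$, or $1$ if there is none. Put
\[
\tau=\min_j\tau_j,\qquad A_j=\int_0^{\tau_j}|v_j|^2dt,\qquad S_j=\{L_j^*(1)\ge1\}.
\]
Define cutoffs
\[
\chi_1(t)=\one_{\{L_1^*(t)<3\}},\qquad
\chi_j(t)=\min\big(1,(3-L_j^*(t))_+\big)\quad(j=2,3),
\]
and set
\[
\chi=\min_j\chi_j,\qquad a_j=\chi_jv_j,\qquad\mu_j^2=\E\int_0^1|a_j|^2dt.
\]
Each $\chi_j$ is adapted to $B_j$, vanishes after $\tau_j$, and is identically $1$ off $S_j$. Since $F\ge e^{-6}$ up to time $\tau$, \eqref{eq:ito} gives
\begin{equation}\label{eq:V}
\E\int_0^\tau|V|^2dt\lesssim\delta.
\end{equation}

The first part of the next lemma is a standard energy estimate for BMO martingales.

\begin{lemma}\label{lem:energy}
For each $j$:
\begin{enumerate}
\item[(i)] $\E\int_0^{\tau_j}Z|v_j|^2dt\le12\,\E\max_tZ(t)$ for every continuous adapted $Z\ge0$.
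\item[(ii)] $\E A_j^k\lesssim\eps^2$ for $k=1,2,3,4$.
\item[(iii)] $\PP(S_j)+\E(\sqrt{\varphi_j}-1)^2\lesssim\mu_j^2\lesssim\eps^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For any stopping time $\sigma$, on the event $\{\sigma<\tau_j\}$,
\[
\E\Big[\int_\sigma^{\tau_j}|v_j|^2dt\Bigm|\scriptf_\sigma\Big]=2\E[L_j(\sigma)-L_j(\tau_j)\mid\scriptf_\sigma]\le12.
\]
Apply this to the first time at which $Z$ exceeds $\lambda$, and integrate over $\lambda>0$. This proves (i). The choice $Z(t)=(\int_0^{t\wedge\tau_j}|v_j|^2)^{k-1}$ gives $\E A_j^k\le12k\,\E A_j^{k-1}$.

By It\^o's formula, every stopping time $\sigma\le1$ satisfies
\begin{equation}\label{eq:sqrt}
\E\big(M_j(\sigma)^{1/2}-1\big)^2=2-2\E M_j(\sigma)^{1/2}=\tfrac14\E\int_0^\sigma M_j^{1/2}|v_j|^2dt.
\end{equation}
Taking $\sigma=1$ gives $\mu_j^2\le\E A_j\lesssim\eps^2$, and (ii) follows.

Now let $\sigma$ be the first time at which $|L_j|=1$, or $1$ if there is none. The right side of \eqref{eq:sqrt} is $O(\mu_j^2)$, and the left side is $\gtrsim\PP(S_j)$. Finally, $\E(M_j(\sigma)^{1/2}-M_j(1)^{1/2})\le e^{1/2}\PP(S_j)$. Hence $2-2\E M_j(1)^{1/2}\lesssim\mu_j^2$ as well.
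\end{proof}

The processes $L_2$ and $L_3$ stay close to one another.

\begin{lemma}\label{lem:together}
Let $K=\max_{t\le\tau}|L_2(t)-L_3(t)|$. Then $K\le K_0+\sqrt\kappa K_1$, where
\[
\E K_0^2\lesssim\delta/\theta_2,\qquad\E K_1^2+\E K_1^4\lesssim\eps^2.
\]
In particular, $\E K^2\lesssim\kappa\eps^2$.
\end{lemma}

\begin{proof}
We have
\[
d(L_2-L_3)=v_2\cdot d(B_2+B_3)-(v_2+v_3)\cdot\big(dB_3+\tfrac12(v_2-v_3)\,dt\big).
\]
Substitute $v_2+v_3=w_3^{-1}V+r$, where
\[
r=w_3^{-1}\big((w_3-w_2)v_2-w_1v_1\big),\qquad|r|\lesssim\sqrt\kappa\,(|v_1|+|v_2|).
\]
Let $K_0$ be the maximum modulus on $[0,\tau]$ of the contribution of $w_3^{-1}V$, and let $\sqrt\kappa K_1$ be that of the remaining terms.

Let $A=\sum A_j$, and recall that $|u_2+u_3|^2\le4\kappa$. After division by $\sqrt\kappa$, the remaining terms consist of a martingale with quadratic variation $O(A)$ and a process with total variation $O(A)$. The bounds for $K_1$ follow from the Burkholder--Davis--Gundy inequality and Lemma~\ref{lem:energy}(ii).

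The stochastic integral in $K_0$ is controlled by Doob's inequality and \eqref{eq:V}. For the drift, let $J=\int_0^\tau|V|\,|v_2-v_3|\,dt$ and $J(t)=\E[J\mid\scriptf_t]$. By Cauchy--Schwarz, \eqref{eq:V}, Lemma~\ref{lem:energy}(i) and Doob's inequality,
\begin{align*}
\E J^2&=\E\int_0^\tau J(t)|V|\,|v_2-v_3|\,dt\\
&\lesssim\delta^{1/2}\Big(\E\int_0^\tau J(t)^2(|v_2|^2+|v_3|^2)\,dt\Big)^{1/2}\lesssim\delta^{1/2}(\E J^2)^{1/2}.
\end{align*}
Since $J$ is bounded, $\E J^2\lesssim\delta$. As $w_3^2\asymp\theta_2$, this proves the bound for $K_0$. The last assertion follows from \eqref{eq:standing}.
\end{proof}

Let $\psi$ be monotone, $1$--Lipschitz, and constant on $[3,\infty)$. Then for all $t$,
\begin{equation}\label{eq:monotone}
\chi_1(t)\big|\psi(L_2^*(t))-\psi(L_3^*(t))\big|
\le\big|\psi(L_2^*(t\wedge\tau))-\psi(L_3^*(t\wedge\tau))\big|\le K.
\end{equation}
Indeed, if $t>\tau$ and $\chi_1(t)=1$, then one of $L_2^*,L_3^*$ equals $3$ at time $\tau$, and the other can only increase afterwards.

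The next lemma is an instance of small set expansion, obtained from hypercontractivity as in \cite{KKL}.

\begin{lemma}\label{lem:smallset}
The event $S^*=\{\max(L_2^*(1),L_3^*(1))\ge2\}$ satisfies
\[
\PP(S^*)\lesssim(\kappa+\ell^{-1})\eps^2.
\]
\end{lemma}

\begin{proof}
Let $\zeta_j=\min(1,(L_j^*(1)-1)_+)$, which is supported in $S_j$. Off $S_1$ we have $|\zeta_2-\zeta_3|\le K$, by \eqref{eq:monotone}. On $S_1$ apply Lemma~\ref{lem:robust}. This gives
\[
\E(\zeta_2-\zeta_3)^2\lesssim\kappa\eps^2+o_\eps(1)\E(\zeta_2-\zeta_3)^2,
\]
so $\E(\zeta_2-\zeta_3)^2\lesssim\kappa\eps^2$.

On the other hand, $\PP(S_j)\le\eps$. By \eqref{eq:twofunction}, H\"older's inequality and \eqref{eq:angles},
\[
\E\zeta_2\zeta_3\le\eps^{(1-\rho)/(1+\rho)}\norm{\zeta_2}_2\norm{\zeta_3}_2\le e^{-\kappa\ell/8}\norm{\zeta_2}_2\norm{\zeta_3}_2.
\]
Therefore $(1-e^{-\kappa\ell/8})\E(\zeta_2^2+\zeta_3^2)\lesssim\kappa\eps^2$. To conclude, use $\one_{S^*}\le\zeta_2^2+\zeta_3^2$ and $1-e^{-x}\ge x/(1+x)$.
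\end{proof}

We can now bound the error caused by using different cutoffs for the indices $2$ and $3$.

\begin{lemma}\label{lem:mismatch}
For $j=2,3$ let $\nu_j=\chi_1\chi_j-\chi$. Then
\[
\E\int_0^1\nu_j^2|v_j|^2dt+\E\,\nu_j(1)^2|\omega_j-1|^2\lesssim\delta/\theta_2+o_\eps(1)\kappa\eps^2.
\]
\end{lemma}

\begin{proof}
We treat $\nu_2=\chi_1(\chi_2-\chi_3)_+$; the other case is identical. Note that $\nu_2$ vanishes after $\tau_2$.

Suppose first that $\kappa\le\ell^{-1/2}$. By \eqref{eq:monotone},
\[
\nu_2(t)\le|\chi_2-\chi_3|(t\wedge\tau)\le K\one_{S^*},
\]
and the middle expression is continuous and adapted. By Lemma~\ref{lem:energy}(i), the quantity to be estimated is $O(\E K^2\one_{S^*})$. By Lemmas~\ref{lem:together} and \ref{lem:smallset},
\[
\E K^2\one_{S^*}\lesssim\delta/\theta_2+\kappa(\E K_1^4)^{1/2}\PP(S^*)^{1/2}\lesssim\delta/\theta_2+\kappa\eps^2\ell^{-1/4}.
\]

Suppose next that $\kappa>\ell^{-1/2}$. Since $\nu_2$ vanishes off $S_3$, the quantity is at most $\E R\one_{S_3}$, where $R=A_2+|\omega_2-1|^2$. This $R$ is a function of $B_2$ with $\E R+\E R^2\lesssim\eps^2$. By \eqref{eq:twofunction} and \eqref{eq:angles},
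\[
\E R\one_{S_3}\lesssim\eps^{4/(1+\rho)}\le\eps^{2+\kappa/4}\le\eps^2e^{-\sqrt\ell/4}\lesssim\kappa\eps^2\ell^{-1/4}.\qedhere
\]
\end{proof}

\section{An approximate linear equation}\label{sec:linear}

Both the moduli and the phases will lead to a relation $\sum_jb_j(B_j)\approx0$. We solve it by expanding in Wiener chaos. In expressions involving the components $b_j^{(k)}$, all three functionals are regarded as elements of one and the same $L^2$ space over Wiener measure.

\begin{lemma}\label{lem:linear}
Let $b_j$ be square integrable functionals with values in a Hilbert space, and let $\scripte=\E|\sum_jb_j(B_j)|^2$. Then
\begin{gather}
\Big|\sum_jb_j^{(0)}\Big|^2+\Norm{\sum_ju_j\otimes b_j^{(1)}}_2^2\le\scripte,\label{eq:low}\\
\sum_{k\ge2}\Big(\norm{b_1^{(k)}}_2^2+\kappa\norm{b_2^{(k)}}_2^2+\kappa\norm{b_3^{(k)}}_2^2\Big)\lesssim\scripte,\label{eq:high}\\
\Var(b_1)\lesssim\scripte+\kappa\E|b_3|^2.\label{eq:first}
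\end{gather}
\end{lemma}

\begin{proof}
By Mehler's formula, passing from $B_i$ to $B_j$ by conditional expectation multiplies the $k$th chaos by $\rho_{ij}^k$. Hence
\[
\scripte=\sum_{k\ge0}\Norm{\sum_ju_j^{\otimes k}\otimes b_j^{(k)}}_2^2,
\]
which gives \eqref{eq:low}.

Let $u_i^\perp$ be a unit vector orthogonal to $u_i$, and let $\{i,i',j\}=\{1,2,3\}$. For $k\ge2$, contract the $k$th tensor with $u_i^\perp\otimes u_{i'}^\perp\otimes u_j^{\otimes(k-2)}$. This shows that the $k$th term is at least
\[
(1-\rho_{ij}^2)(1-\rho_{i'j}^2)\norm{b_j^{(k)}}_2^2,
\]
and \eqref{eq:high} follows from \eqref{eq:angles}. For $k=1$, contraction with $u_2^\perp$ gives $\norm{b_1^{(1)}}_2^2\lesssim\scripte+\kappa\norm{b_3^{(1)}}_2^2$. Together with \eqref{eq:high}, this proves \eqref{eq:first}.
\end{proof}

For the low orders we need two facts about vectors $x_1,x_2,x_3$ in a Hilbert space:
\begin{align}
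\sum_j|x_j|^2&\le\Big|\sum_ju_j\otimes x_j\Big|^2+\Big|\sum_j\hat w_jx_j\Big|^2,\label{eq:vec1}\\
\sum_j|x_j|^2&\lesssim\theta^{-1}\Big|\sum_jw_ju_j\otimes x_j\Big|^2+\Big|\sum_jx_j\Big|^2.\label{eq:vec2}
\end{align}
The first holds because the Gram matrix of the $u_j$ has kernel $\R\hat w$, while its other eigenvalues are those of $\sum u_j\otimes u_j\ge I$. The second holds because, by \eqref{eq:frame},
\[
\Big|\sum_jw_ju_j\otimes x_j\Big|^2=\sum_{i<j}\theta_i\theta_j|x_i-x_j|^2\ge\frac\theta3\big(|x_1-x_3|^2+|x_2-x_3|^2\big).
\]

\section{The moduli are nearly constant}\label{sec:moduli}

Regard $a_j$ as a functional of $B_j$ with values in $L^2([0,1];\R^d)$.

\begin{lemma}\label{lem:modeq}
$\displaystyle\E\int_0^1\Big|\sum_jw_ja_j\Big|^2dt\lesssim\delta+o_\eps(1)\theta\eps^2$.
\end{lemma}

\begin{proof}
Denote the left side by $\scripte$. There is a pointwise identity
\[
\sum_jw_ja_j=\chi V+w_1(\chi_1-\chi)v_1+\sum_{j=2,3}w_j\nu_jv_j+(1-\chi_1)(w_2a_2+w_3a_3).
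\]
We bound $\E\int|\cdot|^2dt$ for each of the four terms.

The first contributes $O(\delta)$, by \eqref{eq:V}. The second contributes at most $w_1^2\E A_1(\one_{S_2}+\one_{S_3})$, which is $o_\eps(1)\theta\eps^2$ by Lemma~\ref{lem:rare}. The third contributes $O(\delta)+o_\eps(1)\theta\eps^2$, by Lemma~\ref{lem:mismatch} and the relation $\kappa\theta_2=\theta$.

For the fourth, use $1-\chi_1\le\one_{S_1}$ and apply Lemma~\ref{lem:robust} to $b_j=\theta_2^{-1/2}w_ja_j$. The required fourth moment bound follows from $\E A_j^2\lesssim\eps^2$. The contribution is at most
\[
o_\eps(1)\Big(\E\int_0^1|w_2a_2+w_3a_3|^2dt+\theta\eps^2\Big)\le o_\eps(1)(\scripte+\theta\eps^2),
\]
because $w_1^2\mu_1^2\lesssim\theta\eps^2$. The term $o_\eps(1)\scripte$ is absorbed on the left.
\end{proof}

\begin{lemma}\label{lem:moduli}
$\sum_j\mu_j^2\lesssim\theta^{-1}\delta+\Pi(h)^2+o_\eps(1)\eps^2$.
\end{lemma}

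\begin{proof}
Let $N_j=\int_0^1a_j\cdot dB_j$. Then $\norm{N_j-2\Re h_j}_2\lesssim\eps$. Off $S_j$ we have $|\log\varphi_j|<1$, and so
\[
N_j=\log\varphi_j+\tfrac12A_j=2\Re h_j+O(|h_j|^2+A_j).
\]
Using Cauchy--Schwarz on $S_j$, we obtain $\norm{N_j-2\Re h_j}_1\lesssim\eps^2$. By \eqref{eq:lowchaos},
\[
\norm{N_j^{(k)}-2\Re h_j^{(k)}}_2\lesssim\eps^{3/2}\qquad(k=1,2).
\]
The chaos components of an adapted process are adapted. The It\^o integral is a linear isometry on adapted processes, and it sends $a_j^{(k)}$ to $N_j^{(k+1)}$. Consequently
\begin{equation}\label{eq:tangent}
\Norm{\sum_ju_j\otimes a_j^{(0)}}_2^2+\Norm{\sum_ja_j^{(1)}}_2^2\lesssim\Pi(h)^2+\eps^3.
\end{equation}

Apply Lemma~\ref{lem:linear} to $b_j=w_ja_j$, so that $\scripte$ is the quantity bounded in Lemma~\ref{lem:modeq}. By \eqref{eq:high},
\[
\sum_j\sum_{k\ge2}\norm{a_j^{(k)}}_2^2\lesssim\theta^{-1}\scripte.
\]
For $k=0$ use \eqref{eq:vec1} and $|w|^2\gtrsim\theta$. For $k=1$ use \eqref{eq:vec2}. In both cases, \eqref{eq:low} and \eqref{eq:tangent} give
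\[
\sum_j\norm{a_j^{(k)}}_2^2\lesssim\theta^{-1}\scripte+\Pi(h)^2+\eps^3.
\]
Since $\mu_j^2=\sum_k\norm{a_j^{(k)}}_2^2$, the lemma follows.
\end{proof}

By Lemma~\ref{lem:energy}(iii), this proves Proposition~\ref{prop:local} for nonnegative functions.

\section{Extension to complex-valued functions}\label{sec:phases}

We begin by adjusting two constant phases. Multiplying $g_j$ by $e^{i\beta}$ with $\beta=O(\eps)$ preserves \eqref{eq:standing}. It leaves $\delta$, $\Var(h_j)$ and the processes $M_j$ unchanged, and it changes $\Pi(h)$ by $O(\eps^2)$. Such a change is therefore harmless.

Since $\E\chi_1(1)\omega_1=1+O(\eps)$, we may rotate $g_1$ in this way so that
\begin{equation}\label{eq:real}
\E\,\chi_1(1)\omega_1\in\R.
\end{equation}
Next write $\Lambda(g)=e^{i\beta}|\Lambda(g)|$, with $|\beta|\le\pi$. Then
\begin{equation}\label{eq:phasedeficit}
\tfrac12\E\,F(1)|\omega_1\omega_2\omega_3-e^{i\beta}|^2=\E F(1)-|\Lambda(g)|\le\delta.
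\end{equation}
With probability at least $\frac12$, all three $|h_j|$ are $O(\eps)$. On that event $F(1)\asymp1$ and $\omega_1\omega_2\omega_3=1+O(\eps)$. Since $\delta\le\eps^2$, it follows that $\beta=O(\eps)$. After rotating $g_3$, we may assume that $\beta=0$.

In the rest of this section, all cutoffs are evaluated at $t=1$. Set
\[
y_1=\omega_1-1,\quad y_2=\omega_2-1,\quad y_3=1-\overline{\omega_3},\qquad b_j=\chi_jy_j.
\]
Each $b_j$ is a function of $B_j$, with $|b_j|\le2$ and $\E|b_j|^2\lesssim\eps^2$.

\begin{lemma}\label{lem:phaseeq}
$\E|b_1+b_2+b_3|^2\lesssim\delta/\theta_2+o_\eps(1)\kappa\eps^2$.
\end{lemma}

\begin{proof}
Denote the left side by $\scripte$. By \eqref{eq:real} and $\chi_1^2=\chi_1$,
\[
\E b_1=\E\chi_1(\Re\omega_1-1)=-\tfrac12\E|b_1|^2.
\]
So $|\E b_1|^2\lesssim\eps^2\E|b_1|^2$, and \eqref{eq:first} gives
\begin{equation}\label{eq:b1}
\E|b_1|^2\lesssim\scripte+\kappa\eps^2,\qquad\text{hence also}\qquad\E|b_2+b_3|^2\lesssim\scripte+\kappa\eps^2.
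\end{equation}

Since $\sum y_j=\omega_1\omega_2-\overline{\omega_3}-y_1y_2$, we have
\begin{align*}
\sum_jb_j={}&\chi(\omega_1\omega_2-\overline{\omega_3})+\big[(\chi_1-\chi)y_1-\chi y_1y_2\big]\\
&+\sum_{j=2,3}\nu_jy_j+(1-\chi_1)(b_2+b_3).
\end{align*}
The first term has second moment $O(\delta)$ by \eqref{eq:phasedeficit}, because $F(1)\ge e^{-6}$ where $\chi>0$. The third term is controlled by Lemma~\ref{lem:mismatch}.

The squared modulus of the bracket is $O\big(|b_1|^2(\one_{S_2}+\one_{S_3}+|y_2|^2)\big)$. Apply Lemma~\ref{lem:rare} with $R=|b_1|^2$ and with $s$ equal in turn to $\one_{S_2}$, $\one_{S_3}$ and $|y_2|^2/4$. Apply Lemma~\ref{lem:robust} to the fourth term, with $s=\one_{S_1}$. By \eqref{eq:b1}, these two terms contribute $o_\eps(1)(\scripte+\kappa\eps^2)$. Absorbing $o_\eps(1)\scripte$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
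By \eqref{eq:polar} and the bound $\PP(S_j)\lesssim\eps^2$, the functional $b_j-i\Im h_j$ is $O(\eps^2)$ in $L^1$ and $O(\eps)$ in $L^2$. So \eqref{eq:lowchaos} gives
\[
\Norm{\sum_j\hat w_jb_j^{(1)}}_2^2\lesssim\Pi(h)^2+\eps^3.
\]
Use \eqref{eq:low} and \eqref{eq:vec1} for the first chaos, and \eqref{eq:high} for the higher ones. With Lemma~\ref{lem:phaseeq}, we obtain
\[
\sum_j\Var(b_j)\lesssim\kappa^{-1}\E\Big|\sum_jb_j\Big|^2+\Pi(h)^2+\eps^3\lesssim\theta^{-1}\delta+\Pi(h)^2+o_\eps(1)\eps^2.
\]
Finally, $1+h_j=\omega_j+(\sqrt{\varphi_j}-1)\omega_j$, while $\Var(\omega_j)=\Var(y_j)$ and $|y_j-b_j|\le2\cdot\one_{S_j}$. By Lemma~\ref{lem:energy}(iii),
\[
\Var(h_j)\lesssim\Var(b_j)+\mu_j^2.
\]
Lemma~\ref{lem:moduli} now completes the proof.
\end{proof}

The lower bound in \eqref{eq:main} is thus established.

\section{Optimality and consequences}

\begin{proof}[Conclusion of the proof of Theorem~\ref{thm:main}]
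Consider the upper bound. By the symmetries used in Lemma~\ref{lem:local}, it suffices to show that $\delta(g)\lesssim\eta^2$ whenever $g_j^\sharp=1+h_j$ and $\eta^2=\sum\norm{h_j}_2^2\le1$. Let $\varphi_j=|g_j|^{p_j}$. The pointwise bound
\[
|\Re g_j-1-c_j(\varphi_j-1)|\lesssim|h_j|^2
\]
gives $\Re\E(g_j-1)=O(\eta^2)$. Write $g_j=1+k_j+l_j$, where $l_j=g_j\one_{\{\varphi_j>4\}}$. Then
\[
|k_j|\lesssim\min(1,|h_j|),\qquad|l_j|\le|l_j|^{p_j}\le4|h_j|^2.
\]

Expand $\Lambda(g)$, and consider a term with at least two factors other than $1$. If it has no factor $l_j$, it is $O(\eta^2)$ by Cauchy--Schwarz. If it has exactly one, it is $O(\norm{l_j}_1)=O(\eta^2)$. If it contains both $l_i$ and $l_j$, Young's inequality bounds it by $O(\eta^{2c_i+2c_j})$, and $c_i+c_j\ge1$. Hence $\Re\Lambda(g)=1+O(\eta^2)$, as required.

To see that $\theta$ is optimal, take $g_2=g_3=1$ and $g_1(x)=(\sqrt2e^{-x_1^2/2})^{c_1}$. Then
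\[
\Lambda(g)=2^{c_1/2}(1+c_1)^{-1/2}\ge2^{-\theta/2}\ge1-\theta.
\]
The distance to a triple \eqref{eq:extremizers} does not increase when we take absolute values and then pass to the marginals in $x_1$. The marginals of $\varphi_1\gamma$ and $\varphi_2\gamma$ are Gaussians with variances $\frac12$ and $1$, whereas those arising from \eqref{eq:extremizers} have a common variance. For $j=1$ or $j=2$, the two variances being compared therefore differ by a factor of at least $\sqrt2$. The square roots of two Gaussian densities on $\R$ with standard deviations $s,s'$ have inner product at most $(2ss'/(s^2+s'^2))^{1/2}$. Hence $D(g)\gtrsim1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pair}]
Normalize $f$ and $g$, and choose a unit vector $f_3\in L^{r'}$ with $\scriptt(f,g,f_3)=\norm{f*g}_r$. By Theorem~\ref{thm:main}, and since the infimum defining $D$ is attained when $D<1$, some extremizing pair $(F,G)$ of unit vectors satisfies
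\[
\norm{f^\sharp-F^\sharp}_2^2+\norm{g^\sharp-G^\sharp}_2^2\lesssim\delta/\theta.
\]
It remains to apply the classical estimates for the Mazur map, as in \cite{ammari}. If $p\ge2$, then $|f-F|\le3|f^\sharp-F^\sharp|^{2/p}$. If $p<2$, then
\[
|f-F|\le2|f^\sharp-F^\sharp|\,(|f^\sharp|+|F^\sharp|)^{2/p-1},
\]
and we use H\"older's inequality. In both cases $\norm{f-F}_p\le4\norm{f^\sharp-F^\sharp}_2^{2/\max(2,p)}$. The same argument applies to $g$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:epi}]
Let $f_1,f_2$ be the densities of $\sqrt\lambda X$ and $\sqrt{1-\lambda}\,Y$, and let $\Delta$ denote the left side of the asserted inequality. By convexity of $t\log_+t$, the entropy of $f_1*f_2$ is well defined in $(-\infty,\infty]$. We may assume that it is finite.

Suppose first that $f$ and $g$ are bounded. For small $s>0$, use the exponents given by
\[
(\theta_1,\theta_2,\theta_3)=(\lambda s,\,(1-\lambda)s,\,1-s),
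\]
for which $\theta\ge\lambda(1-\lambda)s$. By dominated convergence, any bounded probability density $k$ with finite entropy satisfies
\[
\log\norm k_{1/(1-s)}=s\int k\log k+o(s)\qquad(s\to0).
\]
Moreover
\[
2\log\bA=\sum_j(\theta_j\log\theta_j-c_j\log c_j)=s\big(\lambda\log\lambda+(1-\lambda)\log(1-\lambda)\big)+o(s).
\]
Since $\ent(\sqrt\lambda X)=\ent(X)+\frac d2\log\lambda$, and similarly for $Y$, we obtain
\[
1-\frac{\norm{f_1*f_2}_{1/(1-s)}}{\bA^d\norm{f_1}_{p_1}\norm{f_2}_{p_2}}=s\Delta+o(s).
\]

Normalize $f_1,f_2$ and choose $f_3$ by duality, as above. By Theorem~\ref{thm:main}, the resulting triple satisfies $\lambda(1-\lambda)D^2\lesssim\Delta+o(1)$. For $j=1,2$, apply to its $j$th component and to $G_j$ the norm-preserving dilation by which $x$ is replaced by $w_jx/\sqrt s$. For any $G\in\frakG$, the densities $|G_1|^{p_1}$ and $|G_2|^{p_2}$ then have equal covariances. Since $w_1^2/s\to\lambda$ and $w_2^2/s\to1-\lambda$, the normalized and dilated functions $f_1^\sharp,f_2^\sharp$ converge in $L^2$ to $\sqrt f,\sqrt g$. Letting $s\to0$ proves the corollary for bounded densities.

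In general, apply this case to the normalizations of $f\one_{\{f\le n\}}$ and $g\one_{\{g\le n\}}$. Their entropies converge to $\ent(X)$ and $\ent(Y)$, and their square roots converge in $L^2$ to $\sqrt f$ and $\sqrt g$. Before normalization, the corresponding densities $k_n$ of the sum increase to $k=f_1*f_2$, and $|k_n\log k_n|\le|k\log k|+k$. So the entropy of the sum converges as well, and the inequality passes to the limit.
\end{proof}

\end{document}
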